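\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\bG}{\overline{G}}

\title{Gaussian asymptotics for cover times of\\ nonreversible Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When the cover time of a reversible Markov chain is much larger than its hitting times, it is asymptotic to half the square of the expected maximum of a Gaussian field. This was conjectured by Ding, Lee and Peres and proved by Zhai, using an isomorphism theorem that requires reversibility. We prove the same formula for all nonreversible chains that satisfy a sector condition. More generally, we determine exactly which families of chains obey the formula uniformly over all sets of states. The only obstruction is a long sequence of states that is faster to tour in one direction than in the other. For families without this obstruction, concentrated cover times can be computed to any fixed relative accuracy in deterministic polynomial time. The main step is a Ramsey-type theorem, which splits the state space into few pieces on which the Green function is close to that of a tree.
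\end{abstract}

\section{Introduction}

\subsection{Setting}
Let $P$ be an irreducible transition matrix on a finite set $V$, with stationary distribution $\pi$. We run the chain $(X_t)_{t\ge 0}$ in continuous time at rate one, which does not affect expected hitting or cover times. Let $T_y$ be the hitting time of $y$, and put
\[
H(x,y):=\E_xT_y,\qquad \kappa(x,y):=H(x,y)+H(y,x),\qquad \thit:=\max_{x,y}H(x,y).
\]
The cover time of a nonempty set $W\subseteq V$ is
\[
\tcov(W):=\max_{x\in W}\E_x\max_{y\in W}T_y,
\]
and we write $\tcov:=\tcov(V)$.

Commute times are squared Euclidean distances even without reversibility~\cite{DS}; the reason is recalled in Section~\ref{localsec}. So there is a centered Gaussian vector $(\eta_x)_{x\in V}$ with
\[
\E(\eta_x-\eta_y)^2=\kappa(x,y).
\]
The quantities
\[
M(W):=\E\max_{x\in W}\eta_x,\qquad \Delta(W):=\max_{x,y\in W}\sqrt{\kappa(x,y)}
\]
depend only on $\kappa$. For simple random walk on a graph with edge set $E$, one can take $\eta$ to be $\sqrt{2|E|}$ times the Gaussian free field.

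Zhai~\cite{Zhai}, confirming a conjecture of Ding, Lee and Peres~\cite{DLP}, proved that every sequence of reversible chains with $\thit=o(\tcov)$ satisfies
\begin{equation}\label{gauss}
\tcov=\Bigl(\frac12+o(1)\Bigr)M(V)^2 .
\end{equation}
The hypothesis $\thit=o(\tcov)$ is Aldous's condition for concentration of the cover time~\cite{Aldous}. Both sides of \eqref{gauss} make sense for every chain. This paper answers the question of when the formula survives without reversibility.

\subsection{Main result}
Let $\me(f,g):=\sum_x\pi(x)f(x)\,(I-P)g(x)$ be the Dirichlet form. The chain satisfies the \emph{sector condition} with constant $\omega$ if
\begin{equation}\label{sector}
|\me(f,g)|\le\omega\sqrt{\me(f,f)\,\me(g,g)}\qquad\text{for all real } f,g.
\end{equation}
Reversible chains satisfy it with $\omega=1$. It holds with a constant independent of the size of the state space for mean zero walks on tori, for Eulerian digraphs that decompose into short cycles, and for mean zero exclusion processes~\cite{Varadhan}.

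\begin{thm}\label{mainthm}
For every $\ve>0$ and $\omega\ge1$ there is a constant $K$ with the following property. For every chain satisfying \eqref{sector} and every nonempty $W\subseteq V$,
\begin{equation}\label{mainineq}
\bigl|\sqrt{2\tcov(W)}-M(W)\bigr|\le\ve M(W)+K\Delta(W).
\end{equation}
In particular, \eqref{gauss} holds for every sequence of chains with bounded sector constants and $\thit=o(\tcov)$.
\end{thm}

Theorem~\ref{mainthm} is proved in Section~\ref{mainproof}. Some hypothesis is needed: Section~\ref{skipsec} gives a random walk on the cycle with $\thit=o(\tcov)$ for which \eqref{gauss} fails. In the rest of this section we identify the exact hypothesis, extend the formula to prescribed occupation times, and give an algorithmic consequence. Section~\ref{examplesec} contains examples, and Section~\ref{proofsec} contains the proofs.

\subsection{A necessary and sufficient condition}
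Write $H(x,y,z):=H(x,y)+H(y,z)+H(z,x)$ for the mean duration of a tour of three states. A reversible chain takes equally long to make such a tour in the two directions~\cite{CTW}. We consider configurations on which this symmetry fails in a consistent way.

\begin{defn}
Let $\delta>0$ and $m\ge2$. Distinct states $x_1,\ldots,x_m$ form a \emph{$\delta$-ladder} if there is a state $o$ such that
\[
H(o,x_j,x_i)-H(o,x_i,x_j)\ge\delta\max_{1\le k\le m}\kappa(o,x_k)\qquad\text{for all } i<j.
\]
A family of chains has \emph{bounded ladders} if, for each $\delta>0$, the lengths of the $\delta$-ladders in its members are bounded.
\end{defn}

\begin{thm}\label{charthm}
For a family of finite irreducible chains, the following are equivalent.
\begin{enumerate}
\item[(i)] The family has bounded ladders.
\item[(ii)] For every $\ve>0$ there is a constant $K$ such that \eqref{mainineq} holds for every chain in the family and every nonempty set $W$ of its states.
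\end{enumerate}
\end{thm}

The proof is in Section~\ref{charproof}. It matters that (ii) concerns all sets $W$, since a ladder may lie in a part of the state space that has no effect on $\tcov(V)$.

\subsection{Prescribed occupation times}
Define the local time at $x$ and its inverse by
\[
L_t(x):=\frac1{\pi(x)}\int_0^t1_{\{X_s=x\}}\,ds,\qquad R_x(\theta):=\inf\{t:L_t(x)>\theta\}.
\]
For $h:W\to[0,\infty)$, let
\[
S(W,h):=\max_{x\in W}R_x(h_x^2/2),\qquad F(W,h):=\E\max_{x\in W}(\eta_x+h_x).
\]
We call $h_x^2/2$ the \emph{demand} at $x$, so that $S(W,h)$ is the time at which all demands have been met. Since $R_x(0)=T_x$, the case $h=0$ is the covering problem. The implication (i)$\Rightarrow$(ii) is a special case of the next result, which is proved in Sections~\ref{localsec}--\ref{demandproof}.

\begin{thm}\label{demandthm}
Consider a family with bounded ladders, and let $\ve>0$. There is a constant $K$ such that for every chain in the family, every $W$ and $h$ as above, and every $o\in W$,
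\[
\bigl|\sqrt{2\,\E_oS(W,h)}-F(W,h)\bigr|\le\ve M(W)+K\Delta(W).
\]
\end{thm}

\subsection{Relation to deterministic approximation}
Hitting times are found by solving linear equations. Meka~\cite{Meka} gave, for each fixed $\ve$, a deterministic polynomial time algorithm that approximates $\E\max_i|Z_i|$ within a factor $1+\ve$ for any centered Gaussian vector $Z$. Together with Theorem~\ref{charthm}, this has the following consequence.

\begin{cor}\label{algcor}
Fix $\ve>0$ and a family with bounded ladders, for instance all chains with a given sector constant. There are a constant $K$ and a deterministic polynomial time algorithm which, given a rational transition matrix from the family, returns a number $\hat t$ with
\[
|\hat t-\tcov|\le\ve\,\tcov+K\,\thit.
\]
\end{cor}

This gives a small relative error when the cover time is concentrated. When $\tcov$ is comparable to $\thit$, it gives only a constant factor. The constants $K$ in this paper come from repeated use of Ramsey's theorem and are very large.

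\subsection{Related works}
For a general chain on $n$ states, the bound of Matthews~\cite{Matthews} determines $\tcov$ within a factor of order $\log n$. For random walks on undirected graphs, Kahn, Kim, Lov\'asz and Vu~\cite{KKLV} reduced the factor to $O((\log\log n)^2)$, and Feige and Zeitouni~\cite{FZ} gave an approximation scheme on trees. Ding, Lee and Peres~\cite{DLP} proved that $\tcov$ has order $M(V)^2$ for all reversible chains. Ding~\cite{Ding} proved \eqref{gauss} for trees and for graphs of bounded degree, and Zhai~\cite{Zhai} proved it for all reversible chains. In the reversible case, Zhai's estimate for $\tcov$ is sharper than \eqref{mainineq}, since it does not need the term $\ve M$.

These three Gaussian results rest on the generalized Ray--Knight theorem~\cite{EKMRS}. Without reversibility, the squared Gaussian field in that theorem is replaced by a permanental process~\cite{EK}, and their arguments do not apply. Sharp asymptotics have been obtained by other methods for particular nonreversible chains, such as walks on random digraphs~\cite{CF}.

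We use the Ray--Knight theorem only on trees. The reduction to trees is Proposition~\ref{treeprop}. It is in the spirit of the metric Ramsey theorems of Bartal, Linial, Mendel and Naor~\cite{BLMN}, but it has arbitrarily small additive error, for which the potential theory of the chain is needed. Its proof borrows the random ordering device of Calinescu, Karloff and Rabani~\cite{CKR}, as used by Mendel and Naor~\cite{MN}. The passage from one scale to all scales uses Talagrand's majorizing measure theorem~\cite{Talagrand} and a standard greedy partition. Our bound on the length of ladders is the classical Hilbert matrix argument for the triangular projection~\cite{KP}.

\section{Examples}\label{examplesec}

\subsection{Digraphs made of short cycles}
Suppose that the flow $\pi(x)P(x,y)$ is a nonnegative combination of directed cycles of length at most $\ell$. This is the case for simple random walk on a digraph whose edges can be partitioned into such cycles. These chains satisfy a sector condition~\cite[Lemma 2.12]{Mathieu}. Indeed, a cycle $(x_i)$ contributes a multiple of
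\[
\sum_i\bigl(f(x_i)-f(x_0)\bigr)\bigl(g(x_i)-g(x_{i+1})\bigr)
\]
to $\me(f,g)$, and the Cauchy--Schwarz inequality gives \eqref{sector} with $\omega=2\ell$. So \eqref{gauss} holds whenever $\ell$ is bounded and $\thit=o(\tcov)$. Nothing is assumed about degrees or mixing times.

\subsection{Mean zero walks on the two-dimensional torus}
Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ} proved that simple random walk covers $(\Z/N\Z)^2$ in expected time $(4/\pi+o(1))N^2(\log N)^2$. Theorem~\ref{mainthm} transfers this result to nonsymmetric walks through a computation of commute times.

\begin{thm}\label{torusthm}
Fix a step distribution on $\Z^2$ with mean zero and covariance matrix $\Sigma$, whose support is finite and generates $\Z^2$. As $N\to\infty$, the corresponding walk on $(\Z/N\Z)^2$ satisfies
\[
\tcov=\Bigl(\frac{2}{\pi\sqrt{\det\Sigma}}+o(1)\Bigr)N^2(\log N)^2.
\]
\end{thm}

The proof is in Section~\ref{torusproof}.

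\subsection{A walk with long ladders}\label{skipsec}
Fix $p\in(0,1)$, and consider the walk on $\Z/n\Z$ that moves forward by $j\ge1$ with probability $(1-p)p^{j-1}$. Its lift to $\Z$ visits the positive integers independently, each with probability $1-p$. The number of laps needed to cover the cycle is therefore a maximum of independent geometric variables. By Wald's identity,
\[
\tcov=\frac{1-p}{\log(1/p)}\,n\log n+O(n).
\]
From $x$, the walk hits a given $y\ne x$ before returning with probability $1/(1+p)$. Hence $\kappa(x,y)=(1+p)n$ for all $x\ne y$. It follows that $\thit=o(\tcov)$ and
\[
\tfrac12M(V)^2=\Bigl(\frac{1+p}{2}+o(1)\Bigr)n\log n.
\]
The true constant is the logarithmic mean of $p$ and $1$, while the Gaussian formula gives their arithmetic mean, which is larger. The proof of Theorem~\ref{charthm} finds this discrepancy inside every long ladder.

\section{Proofs}\label{proofsec}
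Throughout, $C$ denotes universal constants. The letter $K$ denotes constants that depend only on the accuracy parameters in the statement at hand and on the bounds for ladder lengths in the family. Both may change from line to line.

\subsection{Local times and Green functions}\label{localsec}
Fix a root $o$, and let $G(x,y):=\E_xL_{T_o}(y)$. It is standard~\cite[Chapter 2]{AF} that
\begin{equation}\label{green}
G(x,y)=H(x,o)+H(o,y)-H(x,y).
\end{equation}
In particular, $G(x,x)=\kappa(o,x)=\E_oL_{T_x}(o)$, and
\begin{equation}\label{anti}
G(x,y)-G(y,x)=H(o,y,x)-H(o,x,y).
\end{equation}
The transpose of $G$ is the Green function of the time-reversed chain.

The function $g_y:=G(\cdot,y)$ vanishes at $o$ and solves $(I-P)g_y=1_y/\pi(y)$ away from $o$. Thus $\me(f,g_y)=f(y)$ whenever $f(o)=0$, and so
\begin{equation}\label{gram}
G(x,y)=\me(g_y,g_x).
\end{equation}
Hence $\frac12(G+G^{T})$ is positive semidefinite. By \eqref{green}, a centered Gaussian vector with this covariance has squared increments $\kappa$. This constructs $\eta-\eta_o$.

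The Poisson equation $(I-P)f=1_y/\pi(y)-1_o/\pi(o)$ has a solution, because its right side has mean zero. Then $f(X_t)+L_t(y)-L_t(o)$ is a martingale. So for any stopping time $S$ of finite mean with $X_S=o$,
\begin{equation}\label{occupation}
\E_oL_S(y)=\E_oL_S(o)\qquad\text{for all } y.
\end{equation}
Averaging over $y\sim\pi$ shows that the common value is $\E_oS$. Applying \eqref{occupation} with root $x$ gives
\begin{equation}\label{linear}
\E_oL_{R_x(\theta)}(o)=\kappa(o,x)+\theta.
\end{equation}

We measure time by the local time at the root. For the chain started at $o$, which need not lie in $W$, put
\[
\Lambda_o(W,h):=L_{S(W,h)}(o),\qquad
\lambda_o(W,h):=\E_o\Lambda_o(W,h),\qquad
\Phi_o(W,h):=\sqrt{2\lambda_o(W,h)}.
\]
The variable $\Lambda_o(W,h)$ is the maximum of the variables $L_{R_x(h_x^2/2)}(o)$. By \eqref{linear}, $\lambda_o$ is therefore nondecreasing and $1$-Lipschitz in each demand, and deleting a state $x$ with demand zero lowers it by at most $\kappa(o,x)$. By \eqref{occupation}, $\lambda_o(W,h)$ is also the expected time needed to meet all demands and then return to $o$. Consequently,
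\begin{equation}\label{root}
|\lambda_o(W,h)-\lambda_{o'}(W,h)|\le\kappa(o,o').
\end{equation}

The definitions of $L$, $G$ and $\lambda_o$ make sense for any finite irreducible continuous time chain with any normalization of its invariant measure. The identities \eqref{occupation} and \eqref{linear} remain true there, with $\kappa(o,x):=G(x,x)$. We will use this for walks on trees and for the chain watched on a subset.

We need three facts about finite Gaussian vectors. In them and below, $F(W,h)$ is defined by the same formula for real-valued $h$.
\begin{itemize}
\item \emph{Concentration.} If $\kappa(o,x)\le r$ on $W$, then $\max_{x\in W}(\eta_x+h_x)-\eta_o$ is within $\sqrt{2rs}$ of $F(W,h)$ with probability at least $1-2e^{-s}$.
\item \emph{The Sudakov--Fernique inequality and its error bound}~\cite{Chatterjee}. Let $Z,Z'$ be Gaussian vectors in $\mathbb{R}^N$ with equal means. If $\E(Z_i-Z_j)^2\le\E(Z'_i-Z'_j)^2$ for all $i,j$, then $\E\max Z_i\le\E\max Z_i'$. If instead these second moments differ by at most $\gamma$, then
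\begin{equation}\label{sf}
|\E\max Z_i-\E\max Z'_i|\le\sqrt{\gamma\log N}.
\end{equation}
\item \emph{The majorizing measure theorem}~\cite{Talagrand}. Let $B(y,u)$ denote the closed ball in $W$ for the metric $\sqrt\kappa$. There is a probability measure $\mu$ on $W$ such that
\begin{equation}\label{mm}
\max_{y\in W}\int_0^\infty\sqrt{\log\frac1{\mu(B(y,u))}}\,du\le CM(W).
\end{equation}
\end{itemize}

\subsection{Concentration of the local time at the root}
The next lemma is the counterpart of Gaussian concentration. It does not use the hypothesis on ladders.

\begin{lmm}\label{conclmm}
Suppose that $\kappa(o,x)\le r$ for all $x\in W$. Then for $s\ge1$,
\[
\P_o\Bigl(\bigl|\sqrt{2\Lambda_o(W,h)}-\Phi_o(W,h)\bigr|>C\sqrt{rs}\Bigr)\le2e^{-s}.
\]
\end{lmm}

\begin{proof}
Watch the chain only on $W\cup\{o\}$, which preserves local times. Abbreviate $\Lambda:=\Lambda_o(W,h)$ and $\lambda:=\E_o\Lambda$. At time $t$, the unfinished states are those with $R_x(h_x^2/2)>t$, and their remaining demands are $h_x^2/2-L_t(x)$. Let $\Psi_t$ be the value of $\lambda_o$ for these states and demands, with $\Psi_t=0$ if there are none. This process is right-continuous and nonincreasing. It jumps only when the current state is finished, and then by at most $r$.

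Let $t_j:=R_o(jr)$. By the strong Markov property,
\[
N_j:=\E(\Lambda\mid\mathcal F_{t_j})=\min\{\Lambda,jr\}+\Psi_{t_j}.
\]
Thus $|N_j-N_{j-1}|\le r+D_j$, where $D_j:=\Psi_{t_{j-1}}-\Psi_{t_j}$.

Let $R$ be a stopping time with $t_{j-1}\le R\le t_j$. A fresh chain from $o$ can meet the demands remaining at time $R$ by first going to $X_R$, and only then starting to count. Therefore
\[
\Psi_R\le\kappa(o,X_R)+\E\bigl((\Lambda-L_R(o))_+\mid\mathcal F_R\bigr)\le2r+\E(\Psi_{t_j}\mid\mathcal F_R).
\]
Take $R$ to be the first time at which $\Psi$ has dropped by $5kr$ since $t_{j-1}$, or $t_j$ if that is earlier. The drop at time $R$ is at most $(5k+1)r$. By Markov's inequality, a further drop of $4r$ by time $t_j$ has conditional probability at most $1/2$. Hence
\[
\P(D_j\ge5kr\mid\mathcal F_{t_{j-1}})\le2^{-k}\qquad\text{for all } k\ge0.
\]

The increments of the martingale $N_j$ thus have conditional exponential tails at scale $r$. By Bernstein's inequality, for each $J$,
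\[
|N_J-\lambda|\le Cr(\sqrt{Js}+s)
\]
with probability at least $1-2e^{-s}$. Choose $J:=\lceil2\lambda/r+C's\rceil$ with $C'$ large. On this event $N_J<Jr$, which forces $N_J=\Lambda$. So $|\Lambda-\lambda|\le C(\sqrt{\lambda rs}+rs)$, and this implies $|\sqrt\Lambda-\sqrt\lambda|\le C\sqrt{rs}$.
\end{proof}

We will apply such bounds to many variables at once. Suppose that finitely many random variables $Z_1,Z_2,\ldots$ and numbers $z_i$ satisfy $\P(|Z_i-z_i|>\sigma\sqrt s)\le3e^{-s}$ for $s\ge1$. A union bound shows that
\begin{equation}\label{soft}
\xi:=\max_i\bigl(|Z_i-z_i|-3\sigma\sqrt{\log2i}\bigr)_+
\quad\text{satisfies}\quad
\P(\xi>0)\le\tfrac1{10},\quad\E\xi^2\le C\sigma^2.
\end{equation}
Now let $W=W_1\cup W_2\cup\cdots$, with $\kappa(o,x)\le r$ on $W$. Then $\Phi_o(W,h)$ is the $L^2$ norm of $\max_g\sqrt{2\Lambda_o(W_g,h)}$. So Lemma~\ref{conclmm} and \eqref{soft} give
\begin{equation}\label{union}
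\max_g\Phi_o(W_g,h)\le\Phi_o(W,h)\le\max_g\bigl(\Phi_o(W_g,h)+C\sqrt{r\log2g}\bigr).
\end{equation}
By Gaussian concentration, \eqref{union} also holds with $F$ in place of $\Phi_o$.

\subsection{Comparison with walks on trees}
We first record a substitute for Slepian's inequality. Consider a random linear order on a finite set $I$. For nonempty $A\subseteq I$, let $\nu_A$ be the law of the first element of $A$. Call a real matrix $Q$ on $I$ \emph{balanced} for this order if there are numbers $\beta(A)$ such that
\begin{equation}\label{balanced}
\sum_{i\in A}\nu_A(i)Q(i,j)=\beta(A)\qquad\text{whenever } j\in A\subseteq I.
\end{equation}
Define its \emph{value} to be $\sum_{A\ne\emptyset}(-1)^{|A|+1}\beta(A)$. If $\beta(A)=\E\min_{i\in A}Z_i$ for some random variables $Z_i$, then the value is $\E\max_iZ_i$ by inclusion--exclusion.

\begin{lmm}\label{complmm}
Let $Q$ and $Q'$ be balanced for two random orders on $I$, and suppose that they have the same diagonal. If $Q(i,j)\ge Q'(j,i)$ for all $i\ne j$, then the value of $Q$ is at most that of $Q'$.
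\end{lmm}

\begin{proof}
By \eqref{balanced},
\[
\beta(A)-\beta'(A)=\sum_{i,j\in A}\nu_A(i)\nu'_A(j)\bigl(Q(i,j)-Q'(j,i)\bigr).
\]
It therefore suffices to prove, for $i\ne j$, that
\begin{equation}\label{sign}
\sum_{A\supseteq\{i,j\}}(-1)^{|A|}\nu_A(i)\nu'_A(j)\ge0.
\end{equation}
Sample the two orders independently. Let $E$ be the event that $i$ precedes $j$ in the first order and $j$ precedes $i$ in the second. Let $J$ be the set of elements that follow $i$ in the first order and follow $j$ in the second. The first elements of $A$ in the two orders are $i$ and $j$ exactly when $E$ occurs and $A\setminus\{i,j\}\subseteq J$. The sum of $(-1)^{|A|}$ over these sets $A$ is $1_{\{J=\emptyset\}}$. So the left side of \eqref{sign} equals $\P(E\cap\{J=\emptyset\})$.
\end{proof}

Markov chains give balanced matrices as follows. Attach to each $i\in I$ a state $x_i$ and an independent exponential variable $\theta_i$ of mean $b_i>0$. The states need not be distinct. Start the chain at $o$, and order $I$ by the times $R_{x_i}(\theta_i)$, which are almost surely distinct. We claim that
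\begin{equation}\label{clock}
Q(i,j):=G(x_i,x_j)+b_i1_{\{i=j\}}\quad\text{is balanced, with value }\ \E_o\max_iL_{R_{x_i}(\theta_i)}(o).
\end{equation}
To see this, let $R:=\min_{i\in A}R_{x_i}(\theta_i)$, and let $S$ be the first time $t\ge R$ with $X_t=o$. Take $j\in A$. Conditioning on the path and on the other exponential variables, and using $\E\min\{\theta_j,u\}=b_j\P(\theta_j<u)$, we get $\E_oL_R(x_j)=b_j\nu_A(j)$. Hence, by \eqref{occupation},
\[
\E_oL_R(o)=\E_oL_S(o)=\E_oL_S(x_j)=b_j\nu_A(j)+\sum_{i\in A}\nu_A(i)G(x_i,x_j).
\]
This proves \eqref{clock}.

A \emph{tree kernel} on $W$ is a symmetric nonnegative matrix $U$ such that
\[
U(x,z)\ge\min\{U(x,y),U(y,z)\}\qquad\text{for all } x,y,z\in W.
\]
Take a segment $[0,U(x,x)]$ for each $x$, and glue the segments of $x$ and $y$ along $[0,U(x,y)]$. This gives a finite tree with edge lengths, rooted at $0$. We identify $x$ with the end of its segment, allowing several points of $W$ to share a vertex. Consider the walk that crosses each edge at the rate equal to the inverse of its length, with counting measure as invariant measure. Its Green function on $W$ is $U$. Let $\Phi^U(W,h)$ denote the quantity $\Phi_o(W,h)$ for this walk, and let $\eta^U$ be a centered Gaussian vector with covariance $U$.

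\begin{lmm}\label{treelmm}
Let $U$ be a tree kernel on $W$ with $U(x,x)=G(x,x)\le r$ for all $x$.
\begin{enumerate}
\item[(a)] If $G\ge U$ on $W\times W$, then $\Phi_o(W,h)\le\Phi^U(W,h)$. If $G\le U$ there, the reverse inequality holds.
\item[(b)] $|\Phi^U(W,h)-\E\max_x(\eta^U_x+h_x)|\le C\sqrt r$.
\end{enumerate}
\end{lmm}

\begin{proof}
For (a), attach to each $x\in W$, in both chains, $n$ exponential variables of mean $h_x^2/(2\log n)+1/n$. Apply \eqref{clock} and Lemma~\ref{complmm}. As $n\to\infty$, the largest variable at $x$ tends to $h_x^2/2$ in $L^1$. Since $\lambda_o$ is Lipschitz in the demands, the inequalities pass to the limit.

For (b), write $\Lambda$ for $\Lambda_o(W,h)$ on the tree, and $\ell_x$ for the local time at $x$ at time $R_o(t)$. Take $\eta^U$ independent of the walk. The generalized Ray--Knight theorem~\cite{EKMRS} states that
\begin{equation}\label{rk}
\bigl(2\ell_x+(\eta^U_x)^2\bigr)_x\ \overset{d}{=}\ \bigl((\eta^U_x+\sqrt{2t})^2\bigr)_x .
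\end{equation}
Moreover, the vector $(\sqrt{2\ell_x})_x$ is stochastically dominated by $((\eta^U_x+\sqrt{2t})_+)_x$. This is due to Ding~\cite{Ding} for trees and to Zhai~\cite{Zhai} for all networks.

Let $Y:=\max_x(h_x-\eta^U_x)$, so that $\E Y=\E\max_x(\eta_x^U+h_x)$. If $\Lambda<t$, then $\sqrt{2\ell_x}>h_x$ for all $x$. The domination thus gives $\P(\Lambda<t)\le\P(Y<\sqrt{2t})$ for all $t>0$. Hence
\[
\Phi^U(W,h)\ge\E\sqrt{2\Lambda}\ge\E Y.
\]
If $\Lambda>t$, then there is an $x$, determined by the walk, with $2\ell_x\le h_x^2$. For this $x$ we have $(\eta_x^U)^2\le r$ with conditional probability at least $1/2$. By \eqref{rk},
\[
\P(\Lambda>t)\le2\,\P(Y+\sqrt r\ge\sqrt{2t}).
\]
Gaussian concentration for $Y$ now gives $\Phi^U(W,h)\le\E Y+C\sqrt r$.
\end{proof}

\subsection{Splitting into treelike pieces}
From here through Section~\ref{demandproof}, the chain belongs to a family with bounded ladders.

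\begin{prop}\label{treeprop}
Let $\delta\in(0,1)$, and let $W$ be a set of $N$ states with $\kappa(o,x)\le r$ on $W$. Then $W$ can be partitioned into at most $KN^\delta$ sets, on each of which there are tree kernels $U^-$ and $U^+$, with the same diagonal as $G$, such that
\[
U^-\le G\le U^+\le U^-+\delta r.
\]
\end{prop}

In this subsection we divide $G$ by $r$, so that $0\le G\le1$ on $W\times W$. All points and sets below lie in $W$. For a set $A$, let
\[
\psi_A(z,a):=\P_z(T_A<T_o,\ X_{T_A}=a),\qquad a\in A,
\]
where $T_A$ is the hitting time of $A$. This is a subprobability measure on $A$. By the strong Markov property,
\begin{equation}\label{sweep}
G(z,y)\ge\sum_{a\in A}\psi_A(z,a)G(a,y),\qquad\text{with equality if } y\in A.
\end{equation}
Time reversal gives the same statement for the transpose of $G$. In particular, $G(x,y)\le\min\{G(x,x),G(y,y)\}$.

Put $\bG(x,y):=\max\{G(x,y),G(y,x)\}$. Let $\Gamma_q$ be the graph in which distinct $x,y$ are adjacent if $\bG(x,y)>q$. For a set $B$, let $\alpha_q(B)$ be the largest size of a subset of $B$ that is independent in $\Gamma_q$. Let $\mathcal N_q(B)$ consist of $B$ and its neighbors in $\Gamma_q$.

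Call a sequence of distinct points $x_1,\ldots,x_m$ \emph{$\zeta$-homogeneous} if the numbers $G(x_i,x_j)$ with $i<j$ lie in one interval of length $\zeta$, and those with $i>j$ lie in another. By Ramsey's theorem, every sequence that is long enough in terms of $m$ and $\zeta$ has such a subsequence.

\begin{lmm}\label{nbrlmm}
For all $\delta\in(0,1)$ and $k\ge1$ there is $k'$ such that, if $q\ge\delta$ and $\alpha_q(B)\le k$, then $\alpha_{q-\delta}(\mathcal N_q(B))\le k'$.
\end{lmm}

\begin{proof}
Let $Y\subseteq\mathcal N_q(B)$ be independent in $\Gamma_{q-\delta}$, and suppose that $Y$ is very large. For any $z$ and any $y\in Y$, \eqref{sweep} gives $G(z,y)\le\psi_Y(z,y)+q-\delta$. Using the same bound for the transpose, we find that
\begin{equation}\label{claw}
\#\{y\in Y:\bG(z,y)>q-\delta/2\}\le4/\delta\qquad\text{for every } z.
\end{equation}

At most $k$ points of $Y$ lie in $B$. Every other $y\in Y$ has a neighbor $x(y)\in B$ in $\Gamma_q$. Transposing $G$ if necessary, we may assume that $G(x(y),y)>q$ for at least half of these points. Among them, draw an arc from $y$ to $y'\ne y$ if $\bG(x(y),y')>q-\delta/2$. By \eqref{claw}, out-degrees are at most $4/\delta$. So some subset of proportion at least $(1+8/\delta)^{-1}$ spans no arc. On this subset the points $x(y)$ are distinct.

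Fix $m>\max\{k,1+8/\delta^2\}$. By Ramsey's theorem, we obtain $y_1,\ldots,y_m\notin B$ and a $(\delta^2/8)$-homogeneous sequence $x_1,\ldots,x_m\in B$ such that
\[
G(x_i,y_i)>q,\qquad\bG(x_i,y_j)\le q-\delta/2\quad\text{for } i\ne j.
\]
Let $b:=\max_{i\ne j}G(x_i,x_j)$. Since $m>k$, we have $b>q$. Reversing the sequence if necessary, we may assume that the maximum is attained with $i<j$. Then $G(x_1,x_j)\ge b-\delta^2/8$ for all $j\ge2$.

Apply \eqref{sweep} with $z=x_1$ and $A=\{y_1,x_2,\ldots,x_m\}$, and write $\psi:=\psi_A(x_1,\cdot)$. The target $y_1$ gives
\[
q<G(x_1,y_1)\le\psi(y_1)+q-\delta/2,
\]
so $\psi(y_1)>\delta/2$. Choose $j\ge2$ with $\psi(x_j)\le1/(m-1)$. The target $x_j$ gives
\[
b-\frac{\delta^2}8\le G(x_1,x_j)\le\psi(y_1)\Bigl(b-\frac\delta2\Bigr)+(1-\psi(y_1))\,b+\frac1{m-1}\le b-\frac{\delta^2}4+\frac1{m-1}.
\]
This contradicts the choice of $m$.
\end{proof}

The next lemma is the only place where the bound on ladders is used directly.

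\begin{lmm}\label{cliquelmm}
For all $\delta\in(0,1)$ and $k\ge1$ there is $k'$, depending also on the family, with the following property. If $\alpha_q(B)\le k$, then $B$ can be partitioned into at most $k'$ parts so that $G(x,y)\ge q-\delta$ for all distinct $x,y$ in the same part.
\end{lmm}

\begin{proof}
For a set $A$, put
\[
c_A(x):=\sum_{a\in A}\psi_A(x,a)G(a,x).
\]
Up to our normalization, this is the mean local time at $x$ between times $\min\{T_A,T_o\}$ and $T_o$, for the chain started at $x$. So it is nondecreasing in $A$. Starting from $A=\emptyset$, repeatedly add to $A$ a point $x\in B\setminus A$ with $c_A(x)<q-\delta/2$, for as long as there is one.

We claim that this stops after a bounded number of steps. Let $\zeta:=\delta/24$. Fix $m>\max\{k,1+4/\delta\}$ larger than the length of every $\zeta$-ladder. If the process runs for too long, the added points have a $\zeta$-homogeneous subsequence $x_1,\ldots,x_m$. The two intervals in the definition of homogeneity are at distance less than $\zeta$. Otherwise, by \eqref{anti}, the sequence or its reversal would be a $\zeta$-ladder. Hence all $G(x_i,x_j)$ with $i\ne j$ lie in $[b-3\zeta,b]$, where $b$ is their maximum. As before, $b>q$.

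Let $A':=\{x_1,\ldots,x_{m-1}\}$, and let $t\le1$ be the total mass of $\psi_{A'}(x_m,\cdot)$. Some $x_j\in A'$ has mass at most $1/(m-1)$, and for it \eqref{sweep} gives
\[
b-3\zeta\le G(x_m,x_j)\le tb+\frac1{m-1}.
\]
Therefore
\[
c_{A'}(x_m)\ge t(b-3\zeta)\ge b-6\zeta-\frac1{m-1}>q-\frac\delta2.
\]
By monotonicity, $x_m$ could not have been added. This proves the claim.

Let $A$ be the final set. Make each point of $A$ a separate part. Group the points $x\in B\setminus A$ according to the vector $(\lfloor2G(a,x)/\delta\rfloor)_{a\in A}$. The number of parts is bounded. If $x$ and $y$ are in the same group, then \eqref{sweep} gives $G(x,y)\ge c_A(x)-\delta/2\ge q-\delta$.
\end{proof}

\begin{lmm}\label{levellmm}
Let $\delta,\gamma\in(0,1)$. For every $q\ge0$, every set $Y$ of $n$ points has a subset $Y'$ of size at least $n^{1-\gamma}/K$ with the following property. If distinct $x,y\in Y'$ are joined by a path of $\Gamma_q$ inside $Y'$, then $G(x,y)\ge q-\delta$. The constant $K$ does not depend on $q$.
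\end{lmm}

\begin{proof}
We may assume that $q\ge\delta$. Put $l:=\lceil1/\gamma\rceil$, and let $q_t:=q-t\delta/(2l)$ for $0\le t\le l$. Restrict all graphs to $Y$. Let $B_t(x)$ be the ball of radius $t$ around $x$ in $\Gamma_{q_t}$. These sets increase with $t$, so each $x$ has some $t<l$ with
\[
|B_{t+1}(x)|\le n^\gamma|B_t(x)|.
\]
Fix a value of $t$ that works for at least $n/l$ points $x$.

Order $Y$ uniformly at random. Let $I$ be the set of points that precede all their neighbors in $\Gamma_{q_{t+1}}$. Then $I$ is independent in that graph. If the first point of $B_{t+1}(x)$ lies in $B_t(x)$, then it belongs to $I$, because all its neighbors lie in $B_{t+1}(x)$. For each of the chosen points $x$, this has probability at least $n^{-\gamma}$. So for some order, at least $n^{1-\gamma}/l$ points $x$ have $B_t(x)\cap I\ne\emptyset$. Assign each such $x$ to a point $c\in B_t(x)\cap I$, and let $Y_c$ be the set of points assigned to $c$.

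Fix $c\in I$. Start from $\{c\}$ at level $q_t$, and apply Lemma~\ref{nbrlmm} $2l$ times, lowering the level by $\delta/(4l^2)$ each time. It follows that the ball $B$ of radius $2l$ around $c$ in $\Gamma_{q_t}$ satisfies
\begin{equation}\label{ballbd}
\alpha_{q_{t+1}}(B)\le k,
\end{equation}
where $k$ depends only on $\delta$ and $\gamma$.

Say that distinct $c,c'\in I$ conflict if an edge of $\Gamma_q$ joins $Y_c$ to $Y_{c'}$. In that case $c'\in B$, since $2t+1\le2l$. As $I$ is independent in $\Gamma_{q_{t+1}}$, \eqref{ballbd} shows that each $c$ has fewer than $k$ conflicts. So we can color $I$ with $k$ colors so that conflicting points get different colors. Keep only the sets $Y_c$ of the color that accounts for the most points.

Each $Y_c$ lies in the corresponding ball $B$. By \eqref{ballbd} and Lemma~\ref{cliquelmm}, it has a subset of proportion at least $1/k'$ in which distinct points satisfy $G(x,y)\ge q_{t+1}-\delta/2\ge q-\delta$. Let $Y'$ be the union of these subsets. A path of $\Gamma_q$ inside $Y'$ stays in a single $Y_c$, so $Y'$ has the required property.
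\end{proof}

\begin{proof}[Proof of Proposition~\ref{treeprop}]
The property in Lemma~\ref{levellmm} is inherited by subsets. Given a nonempty $Y\subseteq W$, apply that lemma with parameters $\delta/2$ and $\delta^2/4$, successively for all positive multiples $q\le1$ of $\delta/2$. We obtain a set $Y'\subseteq Y$ of size at least $|Y|/(KN^{\delta/2})$ that has the property at all these levels.

For distinct $x,y\in Y'$, define
\[
U^+(x,y):=\max\ \min_i\bG(z_i,z_{i+1}),\qquad U^-(x,y):=(U^+(x,y)-\delta)_+,
\]
where the maximum is over sequences $x=z_0,z_1,\ldots,z_s=y$ of distinct points of $Y'$. On the diagonal, let $U^\pm:=G$. Both matrices are tree kernels, by concatenation of paths and the inequality $\bG(x,z)\le G(x,x)$. Clearly $G\le U^+\le U^-+\delta$.

To check that $U^-\le G$, suppose that $x\ne y$ and $U^+(x,y)>\delta$. Let $q$ be the largest multiple of $\delta/2$ strictly below $U^+(x,y)$. Then $x$ and $y$ are joined by a path of $\Gamma_q$ inside $Y'$. Hence $G(x,y)\ge q-\delta/2\ge U^-(x,y)$.

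Now remove such sets $Y'$ from $W$ one after another. Each removes a proportion at least $1/(KN^{\delta/2})$ of the remaining points. So $W$ is exhausted after at most $KN^{\delta/2}(1+\log N)$ steps, which is at most $KN^\delta$ for a larger $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{demandthm}}\label{demandproof}
We begin with an estimate at a single scale. Its error grows with the number of states. It is important for the induction that this error be charged to each state according to its index.

\begin{lmm}\label{onelmm}
Let $Y=\{x_1,\ldots,x_N\}$, with $\kappa(o,x_i)\le r$ for all $i$. Let $\delta>0$, and define $e(x_i):=\delta\sqrt{r\log2i}$. Then for all $h\ge0$,
\[
F(Y,h-e)-K\sqrt r\le\Phi_o(Y,h)\le F(Y,h+e)+K\sqrt r.
\]
\end{lmm}

\begin{proof}
Take a nonempty $A\subseteq Y$, and apply Proposition~\ref{treeprop} to it with a small parameter $\delta'$. On each part $A'$, Lemma~\ref{treelmm}(a) gives
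\[
\Phi^{U^+}(A',h)\le\Phi_o(A',h)\le\Phi^{U^-}(A',h).
\]
The squared increments of $\eta^{U^\pm}$ differ from those of $\eta$ by at most $2\delta'r$. So by Lemma~\ref{treelmm}(b) and \eqref{sf},
\[
|\Phi_o(A',h)-F(A',h)|\le\sqrt{2\delta'r\log|A|}+C\sqrt r.
\]
There are at most $K|A|^{\delta'}$ parts. Combine them using \eqref{union} for $\Phi_o$ and for $F$. If $\delta'$ is small enough in terms of $\delta$, we get
\begin{equation}\label{unweighted}
|\Phi_o(A,h)-F(A,h)|\le\frac\delta4\sqrt{r\log|A|}+K\sqrt r.
\end{equation}

For $g\ge1$, let $A_g:=\{x_i:2^{g-1}\le\log_2(2i)<2^g\}$, and put $u_g:=\delta\sqrt{r\,2^{g-1}\log2}$. Then $e\ge u_g$ on $A_g$. Since $\log|A_g|\le2^g\log2$, the first term on the right of \eqref{unweighted} is at most $u_g/2$ for $A=A_g$. Also $C\sqrt{r\log2g}\le u_g/2+K\sqrt r$ for all $g$. Therefore \eqref{union} and \eqref{unweighted} give
\[
\Phi_o(Y,h)\le\max_g\bigl(F(A_g,h)+u_g\bigr)+K\sqrt r\le F(Y,h+e)+K\sqrt r,
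\]
and
\[
F(Y,h-e)\le\max_g\bigl(F(A_g,h)-u_g/2\bigr)+K\sqrt r\le\Phi_o(Y,h)+K\sqrt r.
\]
Here the maxima are over those $g$ for which $A_g$ is nonempty.
\end{proof}

\begin{lmm}\label{steplmm}
Let $\delta\in(0,1)$ and $\delta\rho\le\rho'\le\rho$. Suppose that $\kappa(o,x)\le\rho^2$ on a set $A$. Let $A_1,\ldots,A_N$ partition $A$, and let $x_i\in A_i$ satisfy $\kappa(x_i,x)\le\rho'^2$ on $A_i$. Then
\[
|\Phi_o(A,h)-F(A,h)|\le K\rho+\max_i\Bigl(|\Phi_{x_i}(A_i,h)-F(A_i,h)|+C\rho'\sqrt{\log2i}\Bigr),
\]
where $K$ depends on $\delta$ but $C$ is universal.
\end{lmm}

\begin{proof}
Write $\phi_i:=\Phi_{x_i}(A_i,h)$, $f_i:=F(A_i,h)$ and $Y:=\{x_1,\ldots,x_N\}$. We regard sequences indexed by $i$ as functions on $Y$. Let $\Theta_i:=L_{S(A_i,h)}(x_i)$. We first show that, with $\sigma:=C\rho'$ for a suitable $C\ge2$,
\begin{equation}\label{theta}
\P_o\bigl(|\sqrt{2\Theta_i}-\phi_i|>\sigma\sqrt s\bigr)\le3e^{-s}\qquad\text{for } s\ge1.
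\end{equation}
By the strong Markov property at the hitting time of $A_i$, it suffices to consider a starting point $y\in A_i$. Ignoring all visits before $T_{x_i}$ shows that $\Theta_i$ under $\P_y$ is stochastically at most $\Lambda_{x_i}(A_i,h)$. Conversely, start at $x_i$ and ignore all visits before $T_y$. This shows that $\Lambda_{x_i}(A_i,h)$ is stochastically at most the sum of $\Theta_i$ under $\P_y$ and an exponential variable of mean $\kappa(x_i,y)\le\rho'^2$. So \eqref{theta} follows from Lemma~\ref{conclmm}.

Put $e_i:=4\sigma\sqrt{\log2i}$. By \eqref{soft}, with probability at least $9/10$ we have $|\sqrt{2\Theta_i}-\phi_i|<e_i$ for all $i$. On this event,
\[
S\bigl(Y,(\phi-e)_+\bigr)\le S(A,h)\le S(Y,\phi+e).
\]
For indices with $\phi_i\le e_i$, the first inequality uses only that $x_i$ has been visited by time $S(A,h)$. The local times at $o$ at these three times are ordered in the same way. Each of them is concentrated, by Lemma~\ref{conclmm} with $r=\rho^2$. Hence
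\[
\Phi_o\bigl(Y,(\phi-e)_+\bigr)-C\rho\le\Phi_o(A,h)\le\Phi_o(Y,\phi+e)+C\rho.
\]
Since $\delta\rho\sqrt{\log2i}\le e_i$, Lemma~\ref{onelmm} turns this into
\begin{equation}\label{side1}
F(Y,\phi-2e)-K\rho\le\Phi_o(A,h)\le F(Y,\phi+2e)+K\rho.
\end{equation}

On the Gaussian side, let $Z_i:=\max_{x\in A_i}(\eta_x+h_x)-\eta_{x_i}$. Then $\E Z_i=f_i$ and $F(A,h)=\E\max_i(\eta_{x_i}+Z_i)$. Gaussian concentration and \eqref{soft} give
\begin{equation}\label{side2}
F(Y,f-e)-C\rho\le F(A,h)\le F(Y,f+e)+C\rho.
\end{equation}
The function $F(Y,\cdot)$ is monotone and commutes with the addition of constants. So \eqref{side1} and \eqref{side2} imply the lemma.
\end{proof}

Applying Lemma~\ref{steplmm} at every dyadic scale would give a total error of order $M(W)$. We apply it only at every $w$th scale, and choose the residue of the scales modulo $w$ separately for different states.

\begin{proof}[Proof of Theorem~\ref{demandthm}]
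The case $|W|=1$ follows from \eqref{occupation}, so assume that $\Delta:=\Delta(W)>0$. Let $\mu$ be as in \eqref{mm}, and fix a large integer $w$. For $1\le s\le w$, put
\[
\rho_{s,0}:=\Delta,\qquad\rho_{s,j}:=2^{-s-(j-1)w}\Delta\quad\text{for } j\ge1,
\]
and define
\[
E_s(y):=\sum_{j\ge1}\rho_{s,j}\sqrt{\log\frac1{\mu(B(y,\rho_{s,j}/2))}}.
\]
The numbers $\rho_{s,j}$ with $j\ge1$ run through $\Delta/2,\Delta/4,\ldots$ once each. The term with radius $\rho$ is at most four times the integral in \eqref{mm} over $[\rho/4,\rho/2]$. Hence $\sum_sE_s(y)\le CM(W)$ for every $y\in W$. We can therefore partition $W$ into sets $W_1,\ldots,W_w$, some possibly empty, with
\begin{equation}\label{sparse}
E_s(y)\le CM(W)/w\qquad\text{for all } y\in W_s.
\end{equation}

Fix $s$ with $W_s\ne\emptyset$, and write $\rho_j:=\rho_{s,j}$. We construct nested partitions of $W_s$. A cell at level $j$ will have a center in the cell, within distance $\rho_j$ of all its points in the metric $\sqrt\kappa$. At level $0$ the only cell is $W_s$, with any center $o_s$.

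Given a cell $A$ at level $j$, define its children $A_1,A_2,\ldots$ as follows. Among the points of $A$ not yet assigned, let $x_i$ maximize $\mu(B(x,\rho_{j+1}/2))$. Let $A_i$ consist of the unassigned points of $A$ in $B(x_i,\rho_{j+1})$, with center $x_i$. The balls $B(x_i,\rho_{j+1}/2)$ are disjoint and have nonincreasing masses. Therefore
\begin{equation}\label{index}
\mu(B(y,\rho_{j+1}/2))\le\mu(B(x_i,\rho_{j+1}/2))\le1/i\qquad\text{for all } y\in A_i.
\end{equation}
At a sufficiently deep level, all cells are singletons. For a singleton, $\Phi_y(\{y\},h)=h_y=F(\{y\},h)$.

Apply Lemma~\ref{steplmm} with $\delta=2^{-w}$, first to $W_s$, then to a child at which the maximum is attained, and so on. We end at a singleton $\{y\}$ that lies in all the chosen cells. By \eqref{index} and \eqref{sparse},
\[
|\Phi_{o_s}(W_s,h)-F(W_s,h)|\le K\sum_{j\ge0}\rho_j+CE_s(y)\le K\Delta+CM(W)/w.
\]
By \eqref{root}, replacing $o_s$ by $o$ changes the left side by at most $\sqrt2\Delta$. Combining the sets $W_s$ by \eqref{union}, for both $\Phi_o$ and $F$, we obtain
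\[
|\Phi_o(W,h)-F(W,h)|\le K\Delta+CM(W)/w.
\]
Finally, $\lambda_o(W,h)-\E_oS(W,h)$ is the mean time to return to $o$ from a random point of $W$, so it lies in $[0,\Delta^2]$. Choosing $w\ge C/\ve$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{charthm}}\label{charproof}
Theorem~\ref{demandthm} with $h=0$ shows that (i) implies (ii). Now suppose that, for some $\delta\in(0,1)$, the family contains arbitrarily long $\delta$-ladders. Take one, with root $o$. Choose the unit of time so that the largest value of $\kappa(o,\cdot)$ on the ladder is $1$.

Fix a small $\zeta\in(0,\delta/20)$. By the pigeonhole principle and Ramsey's theorem, we can pass to a subsequence $W=\{x_1,\ldots,x_m\}$, with $m$ as large as we like, for which there are $D,a,c\ge0$ with
\[
G(x_i,x_i)\in[D-2\zeta,D-\zeta]\quad\text{for all } i,
\]
\[
G(x_i,x_j)\in[a,a+\zeta],\quad G(x_j,x_i)\in[c,c+\zeta]\quad\text{for } i<j.
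\]
Put $u:=D-a$ and $v:=D-c$. Since $G(x_i,x_j)\le G(x_i,x_i)$, we have $u>0$. By \eqref{anti}, $v-u\ge\delta/2$. Also $v\le2$, and $\Delta(W)^2\le2$ by the triangle inequality for $\kappa$.

For $i\ne j$, we have $\kappa(x_i,x_j)\ge u+v-6\zeta$. Comparison with independent Gaussian variables, by the Sudakov--Fernique inequality, shows that as $m\to\infty$,
\begin{equation}\label{laddergauss}
\tfrac12M(W)^2\ge\Bigl(\frac{u+v}2-3\zeta-o(1)\Bigr)\log m.
\end{equation}

To bound the cover time, let $p:=u/v$. Let $N_1,\ldots,N_m$ be independent positive integer variables with $\P(N_i>n)=p^n$. Order the indices by the values $N_i$, putting the larger index first in case of a tie. Define
\[
Q'(i,j):=c+v1_{\{i=j\}}+(v-u)1_{\{i>j\}}.
\]
If $j\in A$ and exactly $t$ elements of $A$ exceed $j$, then
\[
\sum_{i\in A}\nu'_A(i)Q'(i,j)=c+\frac{(v-u)(1-p^t)+vp^t(1-p)}{1-p^{|A|}}=c+(v-u)\,\E\min_{i\in A}N_i.
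\]
So $Q'$ is balanced, with value $c+(v-u)\E\max_iN_i$.

Let $Q$ be the matrix in \eqref{clock}, with $b_i:=D-G(x_i,x_i)>0$. Its value is at least $\lambda_o(W,0)$. Both $Q$ and $Q'$ have diagonal $D$, and $Q(i,j)\ge Q'(j,i)$ for $i\ne j$. By Lemma~\ref{complmm},
\begin{equation}\label{laddercover}
\tcov(W)\le1+\lambda_o(W,0)\le1+c+(v-u)\sum_{n\ge0}\min\{1,mp^n\}\le\frac{v-u}{\log(v/u)}\log m+C.
\end{equation}

Let $z:=(v-u)/(v+u)$, so that $z\ge\delta/8$. Then $\log(v/u)=\log\frac{1+z}{1-z}\ge2z(1+z^2/3)$, and hence
\[
\frac{v-u}{\log(v/u)}\le\frac1{1+\delta^2/192}\cdot\frac{u+v}2.
\]
Recall that $u+v\ge\delta/2$. If $\zeta$ is small enough in terms of $\delta$, then \eqref{laddergauss} and \eqref{laddercover} show that $2\tcov(W)/M(W)^2$ stays below a constant less than $1$ for all large $m$. At the same time $\Delta(W)/M(W)\to0$. This contradicts (ii). \qed

\subsection{Proofs of Theorem~\ref{mainthm} and Corollary~\ref{algcor}}\label{mainproof}
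By Theorem~\ref{charthm}, to prove \eqref{mainineq} it suffices to bound the length of ladders under \eqref{sector}. Let $x_1,\ldots,x_m$ be a $\delta$-ladder with root $o$, and put $r:=\max_i\kappa(o,x_i)$.

The functions vanishing at $o$ form a Euclidean space with squared norm $\me(f,f)$. By \eqref{sector}, $\me(f,g)=\langle f,Bg\rangle$ on this space, for an operator $B$ of norm at most $\omega$. Put $v_i:=g_{x_i}$ and $u_i:=Bv_i$. By \eqref{gram},
\[
G(x_i,x_j)=\langle u_i,v_j\rangle,\qquad\|v_i\|^2\le r,\qquad\|u_i\|^2\le\omega^2r.
\]
By Hilbert's inequality, the matrix with off-diagonal entries $1/(j-i)$ and zero diagonal has norm less than $4$. Applying this in each coordinate gives
\[
\sum_{i<j}\frac{G(x_i,x_j)-G(x_j,x_i)}{j-i}=\sum_{i\ne j}\frac{\langle u_i,v_j\rangle}{j-i}\le4\omega rm.
\]
By \eqref{anti}, the left side is at least
\[
\delta r\sum_{d=1}^{m-1}\frac{m-d}d\ge\delta rm(\log m-1).
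\]
Thus $m\le\exp(1+4\omega/\delta)$, and \eqref{mainineq} follows. The last assertion of Theorem~\ref{mainthm} follows because $\Delta(V)^2\le2\thit$ and $\ve$ is arbitrary.

For Corollary~\ref{algcor}, compute the covariance of $\eta-\eta_o$ from \eqref{green}. Since $\E\max_{x,y}|\eta_x-\eta_y|=2M(V)$, Meka's algorithm~\cite{Meka} yields a number $\hat M$ within a factor $1+\ve'$ of $M(V)$, for any fixed $\ve'\in(0,1/2)$. Return $\hat t:=\hat M^2/2$. By \eqref{mainineq} with $\ve'$ in place of $\ve$,
\[
\bigl|\sqrt{\hat t}-\sqrt{\tcov}\bigr|\le C\ve'\sqrt{\tcov}+K\sqrt{\thit}.
\]
Hence $|\hat t-\tcov|\le C\ve'\tcov+K\thit$, and it remains to take $\ve'$ small. \qed

\subsection{Proof of Theorem~\ref{torusthm}}\label{torusproof}
Let $\varphi$ be the characteristic function of a step. On $[-\pi,\pi]^2$ we have
\[
1-\varphi(\xi)=\tfrac12\,\xi\cdot\Sigma\xi+O(|\xi|^3),\qquad\operatorname{Re}(1-\varphi(\xi))\ge c|\xi|^2,
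\]
where the constants depend on the step distribution. So $|1-\varphi|\le\omega\operatorname{Re}(1-\varphi)$ for some $\omega$. Since $P$ is diagonal in the Fourier basis, \eqref{sector} holds with this $\omega$ for every $N$.

Let $x\ne0$ be a point of the torus, at distance $|x|$ from the origin. Summing over the nonzero $\xi\in\frac{2\pi}N\Z^2\cap(-\pi,\pi]^2$, we have
\[
\kappa(0,x)=2\sum_\xi(1-\cos\xi\cdot x)\operatorname{Re}\frac1{1-\varphi(\xi)}=4\sum_\xi\frac{1-\cos\xi\cdot x}{\xi\cdot\Sigma\xi}+O(N^2).
\]
The frequencies with $|\xi|\le1/|x|$ contribute $O(N^2)$. Over the other frequencies, the cosine term contributes $O(N^2)$, by summation by parts on dyadic annuli. The remaining term is a Riemann sum for the integral of $1/(\xi\cdot\Sigma\xi)$. This gives, uniformly in $x$,
\[
\kappa(0,x)=\frac{2N^2}{\pi\sqrt{\det\Sigma}}\log|x|+O(N^2).
\]

Let $\kappa_0$ and $M_0$ be the commute times and the expected Gaussian maximum for simple random walk, whose covariance matrix is $I/2$. Then $\kappa=b\kappa_0+O(N^2)$, where $b:=1/(2\sqrt{\det\Sigma})$. By \eqref{sf},
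\[
M(V)=\sqrt b\,M_0+O\bigl(N\sqrt{\log N}\bigr).
\]
Both walks have $\Delta(V)=O(N\sqrt{\log N})$. By \cite{DPRZ} and Theorem~\ref{mainthm} for simple random walk, $\frac12M_0^2=(4/\pi+o(1))N^2(\log N)^2$. Applying Theorem~\ref{mainthm} to the given walk completes the proof. \qed

\end{document}
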